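\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hht}{\mathrm{ht}}
\newcommand{\stat}[2]{\vspace{0.35cm}\noindent{\bf #1} {\em #2}\vspace{0.35cm}}
\newcommand{\claim}[1]{\vspace{0.35cm}\noindent{\bf Claim #1.}}
\newcommand{\pf}{\vspace{0.15cm}\noindent{\em Proof. }}
\newcommand{\done}{\hfill$\square$\vspace{0.35cm}}

\begin{document}

\title{Irreducible symmetric spaces, buildings and lattices of higher rank
do not embed into products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} By a theorem of Buyalo, Dranishnikov and Schroeder,
every symmetric space of rank one embeds quasi-isometrically into a finite
product of binary trees. We show that this fails for all irreducible symmetric
spaces of higher rank, and also for buildings and lattices such as $\SL(3,\Z)$.
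These spaces have no quasi-isometric embedding into any finite product of
Gromov-hyperbolic spaces. They have no coarse embedding into any finite product
of trees of bounded valence, nor into any mapping class group. More generally,
if such a space of rank $r$ embeds coarsely into a product of symmetric spaces
and Bruhat-Tits buildings, then a single factor must have rank at least $r$.

\vspace{0.15cm}

\noindent{\bf MSC-class:} 20F65, 22E40, 51F30, 53C35.

\section*{Introduction}

Many of the spaces of geometric group theory fit inside a finite product of
trees. Hyperbolic groups, and hence symmetric spaces of rank one, embed
quasi-isometrically into finite products of binary trees \cite{BDS}. If infinite
valence is allowed, the same holds for Coxeter groups \cite{DJ} and for mapping
class groups \cite{BBF,Hu}. For symmetric spaces and Euclidean buildings of
higher rank, Lang and Schlichenmaier \cite{LS} obtained a bi-Lipschitz embedding
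into a finite product of metric trees after replacing the distance by a small
power of it. This leaves the problem of whether the distance itself can be
preserved. As far as we know, the problem was open even for
$\SL(3,\R)/\mathrm{SO}(3)$ and for $\SL(3,\Z)$.

The known obstructions lose their force when the number of factors is large.
Fisher and Whyte \cite{FW} obtained strong restrictions on quasi-isometric
embeddings between spaces of {\em equal} rank. Bensaid \cite{Be} proved that,
when the source has no Euclidean factor, the rank cannot decrease under a coarse
embedding; here it is the {\em total} rank of the target that counts. Poincar\'e
profiles do not distinguish a space of higher rank from a product of two trees
\cite{HMT}. Haettel showed that higher rank lattices are not coarse median
\cite{H1} and that their actions on hyperbolic spaces are elementary \cite{H2}.
These two results exclude quasi-isometries and equivariant embeddings, but not
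arbitrary embeddings.

Throughout, $k$ is a local field of characteristic different from 2 and 3, and
$G$ is the group of $k$-points of a connected, almost $k$-simple algebraic group
of $k$-rank $r\geq 2$. We denote by $\X$ either the symmetric space or
Bruhat-Tits building of $G$, or a lattice of $G$ with a word metric. In
particular, $\X$ may be any irreducible symmetric space of non-compact type and
rank $r\geq2$.

\stat{Theorem A.}{The space $\X$ has no quasi-isometric embedding into a finite
product of Gromov-hyperbolic spaces, and no coarse embedding into a finite
product of trees of bounded valence.}

The hyperbolic spaces need not be proper or geodesic. By \cite{LS}, the bound on
the valence cannot be removed from the second assertion.

Theorem A is a case of a more general statement. Following \cite{BST}, a map to
a graph is {\em regular} if it is Lipschitz and its fibers have uniformly
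bounded cardinality. (When $\X$ is not discrete, the map is defined on a net.)
Every coarse embedding of $\X$ into a graph gives a regular map.

\stat{Theorem B.}{Let $Z$ be a finite product of spaces, each of which is either
Gromov-hyperbolic, or a symmetric space of non-compact type or a Bruhat-Tits
building of rank less than $r$. Then:

\noindent $(i)$ there is no quasi-isometric embedding of $\X$ into $Z$;

\noindent $(ii)$ there is no regular map from $\X$ to a graph of bounded degree
that embeds quasi-isometrically into $Z$.}

Together with \cite{BDS}, this shows that {\em a symmetric space of non-compact
type embeds quasi-isometrically into a finite product of trees if and only if
all its irreducible factors have rank one}. Together with \cite{BBF}, where the
mapping class group of a surface of finite type is embedded quasi-isometrically
into a finite product of hyperbolic spaces, it shows that {\em $\X$ embeds
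coarsely into no such mapping class group}. This is a purely metric counterpart
of the superrigidity theorem of Farb, Kaimanovich and Masur \cite{FM,KM}.

There is also an algebraic consequence. Thompson's group $V$ contains no copy of
$\SL(3,\Z)$ because its cyclic subgroups are undistorted. This reason is not
available for the Brin-Thompson groups $nV$ of \cite{Br}, which do have
distorted elements when $n\geq2$ \cite{CS}.

\stat{Corollary C.}{Let $\Gamma$ be a lattice in a connected simple Lie group
with trivial center and real rank at least two. Every homomorphism from $\Gamma$
to $nV$ has finite image.}

The proof comes from one-dimensional dynamics. To show that
$\mathbb{F}_2\ltimes\Z^2$ has no faithful $C^1$ action on the interval, Navas
\cite{Na}, building on Cantwell and Conlon \cite{CC}, considers the $2^n$
products
$$(f^{-n}gf^{n})^{\varepsilon_n}\cdots(f^{-1}gf)^{\varepsilon_1},
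\qquad \varepsilon_j\in\{0,1\},$$
where $g$ is a translation and $f$ is a well chosen hyperbolic element. These
products send an interval to disjoint intervals. They do so in a region where
derivatives are close to 1, so the images shrink too slowly to fit. We count the
same products, with $g$ in the highest root group of $G$. The logarithm of the
derivative is replaced by the variation of a {\em height} on the target, and the
length of the interval by the growth of balls. In each factor of the target, the
rank provides a diagonal element along which the height has almost no drift.
It follows that the $2^n$ products are mapped, on average, into a ball of radius
$o(n)$.

Three other ideas are borrowed. Averaging over an amenable group to make a
coarse map equivariant is a standard device (see for example \cite{Sh}). The use
of an element in the kernel of the Lyapunov functionals comes from work on
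Zimmer's conjecture \cite{BFH,BDZ}. Claim 3 below is in the spirit of
Cornulier's study of length functions \cite{Co}.

Our method says nothing when one factor of the target has rank $r$ or more. We
also do not know whether it extends to all finite dimensional CAT(0) cube
complexes, or to $L^1$.


\section{Existence of heights}
\label{heights}

A {\em height of rank $s$} on a metric space $Z$ is a map $h\colon Z\to\R^s$ for
which there is a constant $C$ with the following properties:

\vspace{0.1cm}

\noindent (H1) \ $|h(z)-h(z')|\leq C\,d(z,z')+C$ for all $z,z'$;

\vspace{0.1cm}

\noindent (H2) \ if $n\geq1$, $D\geq1$, and $z_0,\ldots,z_n$ satisfy
$d(z_j,z_{j+1})\leq D$ and $|h(z_j)-h(z_0)|\leq D$ for all $j$, then
$d(z_0,z_n)\leq C(D+\log n)$.

\vspace{0.1cm}

\noindent The composition of a height with a quasi-isometric embedding is again
a height. Heights are all that we will use about the factors of the target.

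\claim{1} Every Gromov-hyperbolic space has a height of rank 1.

\pf Fix a point $o$ and let $h(z)=d(o,z)$. Property (H1) is clear. Gromov
products based at $o$ satisfy $(z|z'')\geq\min\{(z|z'),(z'|z'')\}-\delta$. For a
chain as in (H2), repeated bisection gives
$$(z_0|z_n)\geq\min_j\,(z_j|z_{j+1})-\delta\lceil\log_2n\rceil
\geq h(z_0)-\tfrac32D-\delta\lceil\log_2n\rceil.$$
Hence
$d(z_0,z_n)=h(z_0)+h(z_n)-2(z_0|z_n)\leq4D+2\delta\lceil\log_2n\rceil$. \done

\claim{2} A symmetric space of non-compact type, or a Bruhat-Tits building, of
rank $s$ has a height of rank $s$.

\pf Let $G'$ be the corresponding semisimple group over a local field $k'$. Let
$N'$ be the unipotent radical of a minimal parabolic subgroup, and let
$A'\cong\Z^s$ be a cocompact lattice in a maximal split torus of that subgroup.
The group $N'A'$ is cocompact in $G'$, so it suffices to find a height on it for
the metric induced by a word metric of $G'$.

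Embed $G'$ into some $\SL(p,k')$ so that $A'$ is diagonal and $N'$ is upper
triangular and unipotent. By the Cartan decomposition, the word length of
$g\in G'$ and the logarithm of its operator norm $\|g\|$ agree up to additive
and multiplicative constants. Let $h(ua)=a\in\Z^s$ for $u\in N'$ and $a\in A'$.
This is a homomorphism, and $a$ is the diagonal part of $ua$, so (H1) holds.

For (H2) we may assume that $z_0=1$. Write $z_j=u_ja_j$. Then
$$u_j^{-1}u_{j+1}=a_j\,(z_j^{-1}z_{j+1})\,a_{j+1}^{-1}=\mathrm{Id}+E_j,$$
where $E_j$ is strictly upper triangular and $\|E_j\|\leq e^{C'D}$ for some
constant $C'$. Any product of $p$ of the matrices $E_j$ vanishes. Expanding
$u_n=\prod_j(\mathrm{Id}+E_j)$ therefore gives
$\|u_n\|\leq p\,(ne^{C'D})^{p-1}$. Thus $\log\|z_n\|=O(D+\log n)$. \done


\section{Preparation arguments: lengths and means}
\label{prep}

Give $G$ the left-invariant word metric $d$ defined by a compact, symmetric,
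generating neighborhood of the identity, and write $|g|=d(1,g)$. We first
replace $\X$ by a discrete subset $\Gamma$ of $G$, with the induced metric.

If $\X$ is the symmetric space or the building, let $\Gamma$ be a maximal subset
of $G$ whose points are at mutual distance at least 3. If $\X$ is a lattice, let
$\Gamma$ be this lattice. In both cases $\Gamma$ is quasi-isometric to $\X$. For
lattices this is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}: in
rank at least two, the word metric of an irreducible lattice is Lipschitz
equivalent to the induced metric. Comparing Haar measures shows that the balls
of $\Gamma$ grow at most exponentially, uniformly in the center. We set
$$\tau(x)=d(x,\Gamma),\qquad x\in G.$$

Fix $\varpi\in k$ with $|\varpi|_k>1$, taking $\varpi=2$ if $k$ is $\R$ or
$\mathbb{C}$. By \cite[Th\'eor\`eme 7.2]{BT}, our algebraic group contains a
$k$-split almost simple subgroup of rank $r$. Let $\Phi^+$ be a set of positive
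roots of this subgroup, let $\hht(\beta)$ be the sum of the coefficients of
$\beta$ in the simple roots, and let $\theta$ be the highest root. Evaluating at
$\varpi$ the cocharacters of the split torus, we get a subgroup $A\cong\Z^r$ of
$G$. Each $\beta\in\Phi^+$ gives a homomorphism $\beta\colon A\to\Z$ and a
proper homomorphism $u_\beta\colon k\to G$, with
\begin{equation}\label{conj}
a\,u_\beta(t)\,a^{-1}=u_\beta(\varpi^{\beta(a)}t),\qquad a\in A,\ t\in k.
\end{equation}
The formula $\|a\|=\max_\beta|\beta(a)|$ defines a norm on $A\otimes\R$. Let $L$
be the solvable group generated by $A$ and the groups $u_\beta(k)$,
$\beta\in\Phi^+$.

A {\em length} on $L$ is a function $\ell\geq0$ such that
$\ell(g^{-1})=\ell(g)$, $\ell(gg')\leq\ell(g)+\ell(g')$, and $\ell(g)\leq K|g|$
for some constant $K$. For a length $\ell$ and $a\in A$, we put
$$\bar\ell(a)=\lim_{n\to\infty}\frac{\ell(a^n)}{n},\qquad
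\Theta(\ell)=\limsup_{n\to\infty}\ \frac1n
\sup_{|t|_k\leq|\varpi|_k^n}\ell(u_\theta(t)).$$
The next claim says that {\em every} direction of $A$ controls the highest root
group. This is where irreducibility is used.

\claim{3} For every length $\ell$ and every $a\neq1$ in $A$, one has
$\Theta(\ell)\leq2^{\hht(\theta)}\,\bar\ell(a)/\|a\|$.

\pf Replacing $a$ by its inverse if needed, choose $\beta\in\Phi^+$ with
$\beta(a)=\|a\|$. Since the root system is irreducible, there are simple roots
$\alpha_1,\ldots,\alpha_p$, with $0\leq p<\hht(\theta)$, such that each
$\beta+\alpha_1+\cdots+\alpha_i$ is a root and the last of these is $\theta$.

Let $N_j$ be the group generated by the $u_\gamma(k)$ with $\hht(\gamma)\geq j$.
We use Chevalley's commutator formula \cite{St}. It gives
$[N_1,N_j]\subset N_{j+1}$. Moreover, if $\alpha$ is simple, $\hht(\gamma)=j$
and $\alpha+\gamma$ is a root, then
$$\big[u_\alpha(1),\,u_\gamma(t)N_{j+1}\big]\subset
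u_{\alpha+\gamma}(c_{\alpha,\gamma}t)\,N_{j+2}.$$
For a Chevalley system $c_{\alpha,\gamma}\in\{\pm1,\pm2,\pm3\}$, so this
constant is nonzero in $k$. As $N_{\hht(\theta)+1}$ is trivial, there is
$c\neq0$ in $k$ such that, for all $t$,
$$u_\theta(t)=\big[u_{\alpha_p}(1),\big[\cdots
[u_{\alpha_1}(1),u_\beta(t/c)]\cdots\big]\big].$$
Hence $\ell(u_\theta(t))\leq2^p\,\ell(u_\beta(t/c))+O(1)$.

Now let $|t|_k\leq|\varpi|_k^n$ and $j=\lceil n/\|a\|\rceil$. By (\ref{conj}),
$u_\beta(t/c)=a^ju_\beta(t')a^{-j}$ with $|t'|_k\leq1/|c|_k$. Therefore
$\ell(u_\theta(t))\leq2^{p+1}\ell(a^j)+O(1)$, uniformly in $t$ and $n$. Dividing
by $n$ proves the claim. \done

We will obtain lengths by averaging. A {\em mean} is a positive linear
functional $m$ on the space of all bounded functions on $G$, with $m(1)=1$.

\claim{4} There is a mean $m$, invariant under right translations by $L$, such
that $m(\{\tau\leq R\})\to1$ as $R\to\infty$.

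\pf Being solvable, $L$ is amenable as an abstract group. If $\Gamma$ is a net,
then $\tau$ is bounded and any $L$-invariant mean will do.

If $\Gamma$ is a lattice, let $\mathrm{vol}$ be the invariant probability
measure on $\Gamma\backslash G$. Consider the means that give mass
$\mathrm{vol}(\Gamma\backslash E)$ to each Borel set $E$ with $\Gamma E=E$. Such
means exist: lift $\mathrm{vol}$ to a Borel fundamental domain and apply the
Hahn-Banach theorem. They form a compact convex set that is invariant under
right translations, so $L$ fixes one of them. The sets $\{\tau\leq R\}$ are
Borel and left $\Gamma$-invariant, and they exhaust $G$. \done

Let $\Omega$ be the Stone-\v{C}ech compactification of the discrete set $G$. The
right translations extend to homeomorphisms of $\Omega$, and $m$ becomes an
$L$-invariant Borel probability measure on it. Every bounded function on $G$
extends continuously to $\Omega$. The integer-valued function $\tau$ extends to
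a continuous map into $[0,\infty]$, which is finite almost everywhere by
Claim~4. Since $G$ is dense, identities and non-strict inequalities between such
functions remain valid on $\Omega$.


\section{The counting argument: metric rigidity}

\subsection{The case of one factor}
\label{one}

Let $Z$ be a metric space with a height $h$ of rank $s<r$, and let $C$ be the
constant in (H1) and (H2). Let $\varphi\colon\Gamma\to Z$ be Lipschitz. (Distinct
points of $\Gamma$ are at distance at least 1, so coarsely Lipschitz maps on
$\Gamma$ are Lipschitz.) Extend $h\circ\varphi$, one coordinate at a time, to a
Lipschitz map $F\colon G\to\R^s$. Let $K$ be a Lipschitz constant for both
$\varphi$ and $F$.

We also extend to $G$ the distance pulled back by $\varphi$. For $x,y\in G$, let
$\hat d(x,y)$ be the minimum of $Kd(x,y)$ and
$$\inf_{\gamma,\gamma'\in\Gamma}\Big[Kd(x,\gamma)
+d_Z\big(\varphi(\gamma),\varphi(\gamma')\big)+Kd(\gamma',y)\Big].$$
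Because $\varphi$ is $K$-Lipschitz, $\hat d$ is a pseudo-metric, and
$\hat d(\gamma,\gamma')=d_Z(\varphi(\gamma),\varphi(\gamma'))$ on $\Gamma$. For
$g\in L$, set
$$b(x,g)=F(xg)-F(x),\qquad e(x,g)=\hat d(x,xg).$$
These functions of $x$ are bounded by $K|g|$, so they extend to $\Omega$. They
satisfy
$$b(x,gg')=b(x,g)+b(xg,g'),\qquad e(x,gg')\leq e(x,g)+e(xg,g'),$$
and $e(x,g^{-1})=e(xg^{-1},g)$. Consequently, if $\Omega'$ is a Borel set of
positive measure that is $L$-invariant modulo null sets, then
$$\ell_{\Omega'}(g)=\frac1{m(\Omega')}\int_{\Omega'}e(x,g)\,dm(x)$$
is a length on $L$. Our goal is to show that $\Theta(\ell_\Omega)=0$.

\claim{5} For almost every $x\in\Omega$ and every $a\in A$, the limit
$$\lambda_x(a)=\lim_{n\to\pm\infty}\frac{b(x,a^n)}{n}$$
exists, and $\lambda_x\colon A\to\R^s$ is a homomorphism. For each $g\in L$, one
has $\lambda_{xg}=\lambda_x$ almost everywhere.

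\pf Fix $a$. Birkhoff's theorem for the invertible map $x\mapsto xa$ shows that
the two limits exist and agree, almost everywhere and in $L^1$. For $g\in L$,
$$b(x,g)+b(xg,a^n)=b(x,a^n)+b(xa^n,a^{-n}ga^n).$$
If $g$ lies in $A$ or in a root group, then by (\ref{conj}) the elements
$a^{-n}ga^n$ stay bounded either as $n\to+\infty$ or as $n\to-\infty$. Dividing
by $n$ and passing to the corresponding limit gives
$\lambda_{xg}(a)=\lambda_x(a)$ almost everywhere. Such elements $g$ generate
$L$, which proves the last assertion.

For $a,a'\in A$ we have $b(x,(aa')^n)=b(x,a^n)+b(xa^n,a'^{\,n})$. Since $m$ and
$\lambda_x(a')$ are invariant under $a$, the last term divided by $n$ tends to
$\lambda_x(a')$ in $L^1$. Hence $\lambda_x(aa')=\lambda_x(a)+\lambda_x(a')$
almost everywhere. As $A$ is countable, the claim follows. \done

\claim{6} For every $a\in A$ and almost every $x$,
$$\limsup_{n\to\infty}\frac{e(x,a^n)}{n}\leq C\,|\lambda_x(a)|.$$

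\pf Put
$$M_n(x)=\max_{0\leq j\leq n}|b(x,a^j)|,\qquad
\Delta_n(x)=\max_{0\leq j\leq n}\tau(xa^j).$$
Suppose first that $x\in G$. Choose $\gamma_j\in\Gamma$ at distance at most
$\Delta_n$ from $xa^j$, and let $z_j=\varphi(\gamma_j)$. Then
$$d_Z(z_j,z_{j+1})\leq K(2\Delta_n+|a|),\qquad
|h(z_j)-h(z_0)|\leq M_n+2K\Delta_n.$$
By (H2),
\begin{equation}\label{disp}
e(x,a^n)\leq2K\Delta_n+C\big(M_n+2K\Delta_n+K|a|+1+\log n\big).
\end{equation}
This inequality extends to all $x\in\Omega$.

By Claim 5, $M_n/n\to|\lambda_x(a)|$ almost everywhere. Birkhoff's theorem,
applied to the bounded function $\tau(xa)-\tau(x)$, shows that $\tau(xa^n)/n$
converges almost everywhere. The limit is 0, since $\tau(xa^n)$ is almost
everywhere finite and its distribution does not depend on $n$. Thus
$\Delta_n/n\to0$ almost everywhere, and the claim follows from (\ref{disp}).
\done

\claim{7} One has $\Theta(\ell_\Omega)=0$.

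\pf View each $\lambda_x$ as a linear map $A\otimes\R\to\R^s$. These maps form a
bounded set. Given $\eta>0$, cut this set into finitely many Borel pieces of
diameter at most $\eta$ in operator norm. By Claim 5, this yields a finite
partition of $\Omega$ into sets that are $L$-invariant modulo null sets.

Let $\Omega'$ be one of these sets, of positive measure, and let $\lambda$ be a
linear map in the corresponding piece. Since $s<r$, the kernel of $\lambda$ is
non-trivial. Approximating a vector of the kernel by a rational one, we find
$a\neq1$ in $A$ with $|\lambda(a)|\leq\eta\|a\|$. Then
$|\lambda_x(a)|\leq2\eta\|a\|$ on $\Omega'$. The functions $e(x,a^n)/n$ are
uniformly bounded, so Claim 6 and Fatou's lemma give
$\bar\ell_{\Omega'}(a)\leq2C\eta\|a\|$. By Claim 3,
$$\Theta(\ell_{\Omega'})\leq2^{\hht(\theta)+1}C\eta.$$
The length $\ell_\Omega$ is a finite convex combination of the lengths
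$\ell_{\Omega'}$, so it obeys the same bound. Finally, $\eta$ is arbitrary.
\done

The element $a$ in this proof depends on the map $\varphi$, but neither the mean
$m$ nor the group $u_\theta(k)$ does. This is what allows any number of factors.


\subsection{The case of a product}
\label{product}

Let $Z=Z_1\times\cdots\times Z_q$, with the sum of the distances, where each
$Z_i$ has a height of rank less than $r$. By Claims 1 and 2, this covers the
spaces of Theorem B.

\claim{8} For every Lipschitz map $\varphi\colon\Gamma\to Z$, there are a
constant $c>0$ and finite sets $E_n\subset\Gamma$ such that
$$\#E_n\geq c\,2^n,\qquad\mathrm{diam}\,\varphi(E_n)=o(n).$$

\pf Apply \S\ref{one} to each coordinate of $\varphi$, and now let $\hat d$ be
the sum of the $q$ resulting pseudo-metrics. Then $\hat d\leq K'd$ for some
$K'$, and $\hat d(\gamma,\gamma')=d_Z(\varphi(\gamma),\varphi(\gamma'))$ on
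$\Gamma$. Consider the set
$$T_n=\big\{\varepsilon_0+\varepsilon_1\varpi+\cdots
+\varepsilon_{n-1}\varpi^{n-1}\colon\ \varepsilon_j\in\{0,1\}\big\}\subset k.$$
It has $2^n$ elements, which are at mutual distance at least 1 and have absolute
value at most $|\varpi|_k^n$. For $t\in T_n$, let
$$v_t=u_\theta(t)=u_\theta(\varpi^{n-1})^{\varepsilon_{n-1}}\cdots
u_\theta(\varpi)^{\varepsilon_1}u_\theta(1)^{\varepsilon_0}.$$
These are the products described in the Introduction. By Claim 7, there are
positive numbers $\omega_n=o(n)$ such that, for all $t\in T_n$, the mean of the
function $x\mapsto\hat d(x,xv_t)$ is at most $\omega_n$.

Fix $R$ with $m(\{\tau\leq R\})\geq9/10$. By the invariance of $m$ and Markov's
inequality, each set
$$G_t=\big\{x\in G\colon\ \tau(xv_t)\leq R,\ \
\hat d(x,xv_t)\leq10\,\omega_n\big\}$$
has mass at least $8/10$. Hence some $x\in G$ belongs to $G_t$ for at least
$2^{n-1}$ values of $t$. For each of these values, choose $\gamma_t\in\Gamma$
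with $d(\gamma_t,xv_t)\leq R$, and let $E_n$ be the set of the $\gamma_t$. Then
$$\mathrm{diam}\,\varphi(E_n)\leq2\,(10\,\omega_n+K'R)=o(n).$$

If $\gamma_t=\gamma_{t'}$, then $|u_\theta(t'-t)|\leq2R$. Since $u_\theta$ is
proper, $t'-t$ lies in a compact subset of $k$ that does not depend on $n$. The
elements of $T_n$ are 1-separated, so the fibers of $t\mapsto\gamma_t$ have
cardinality bounded independently of $n$. Thus $\#E_n\geq c\,2^n$. \done

We can now prove Theorem B. Balls in $\Gamma$ grow at most exponentially, so the
diameter of $E_n$ is at least $c'n$ for some $c'>0$ and all large $n$. Hence no
Lipschitz map $\varphi$ is a quasi-isometric embedding, which proves $(i)$.

For $(ii)$, let $\psi\colon\Gamma\to Y$ be a regular map to a graph of bounded
degree, and let $\iota\colon Y\to Z$ be a quasi-isometric embedding. Apply
Claim 8 to $\varphi=\iota\circ\psi$. The set $\psi(E_n)$ has diameter $o(n)$, so
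it has $e^{o(n)}$ elements. The fibers of $\psi$ are bounded, and therefore
$$c\,2^n\leq\#E_n\leq e^{o(n)}.$$
This is false for large $n$, which proves $(ii)$. Theorem A follows, since a
finite product of trees of bounded valence is a graph of bounded degree.


\subsection{The case of the Brin-Thompson groups}
\label{brin}

Let $\mathcal{C}=\{0,1\}^{\mathbb{N}}$. The group $nV$ consists of the
homeomorphisms of $\mathcal{C}^n$ that are locally of the form
$$(p_1w_1,\ldots,p_nw_n)\mapsto(p_1'w_1,\ldots,p_n'w_n),$$
where the $p_i$ and $p_i'$ are finite words. Let $\kappa(g,x)\in\Z^n$ record the
differences between the lengths of $p_i'$ and $p_i$ for the element $g$ near the
point $x$. This is a cocycle. If $g(x)=x$ and $\kappa(g,x)=0$, then $g$ is the
identity near $x$.

Let $\Gamma$ be as in Corollary C, and suppose that it acts on $\mathcal{C}^n$
through a homomorphism to $nV$ with infinite image. We first find a point with
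trivial stabilizer.

If $y$ has a finite orbit, then its stabilizer $\Gamma_y$ has property (T). Thus
$\Gamma_y$ is finitely generated, and the homomorphism
$\kappa(\cdot,y)\colon\Gamma_y\to\Z^n$ vanishes. It follows that $\Gamma_y$ acts
trivially near $y$. In particular, the points with finite orbit form an open
invariant set. This set is not all of $\mathcal{C}^n$, for otherwise, by
compactness, a subgroup of finite index would act trivially. Its complement
therefore contains an infinite minimal set. By a theorem of Boutonnet and
Houdayer \cite{BH}, every minimal action of $\Gamma$ on an infinite compact
metrizable space is topologically free. Baire's theorem then gives a point
$x=(x^1,\ldots,x^n)$ with trivial stabilizer.

For each $i$, let $\mathcal{T}_i$ be the set of pairs
$(y,j)\in\mathcal{C}\times\Z$ such that $y_{l+j}=x^i_l$ for all large $l$. Join
$(y,j)$ to $(0y,j+1)$ and to $(1y,j+1)$. This makes $\mathcal{T}_i$ a 3-regular
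tree. Consider the map
$$\Gamma\to\mathcal{T}_1\times\cdots\times\mathcal{T}_n,\qquad
\gamma\mapsto\Big(\big(\gamma^{-1}(x)\big)^i,\
\kappa(\gamma^{-1},x)_i\Big)_{1\leq i\leq n}.$$
It is injective because $x$ has trivial stabilizer. It is Lipschitz because the
generators of $\Gamma$ only replace prefixes of bounded length. It is therefore
a regular map, which contradicts Theorem B\,$(ii)$ and proves Corollary C.


\end{document}
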